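\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\ub}{\bar u}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Breakdown of vortex rings with swirl]{Breakdown of Vortex Rings with Swirl under Perturbations Small in Any Sobolev Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional incompressible Euler equations near a steady vortex ring with swirl. For smooth thin rings with a Beltrami core, we prove that for every $k$ there are smooth perturbations, arbitrarily small in $H^k$, for which the vorticity blows up in finite time inside the core. The shortest lifespan among perturbations of size $\delta$ is of order $\log(1/\delta)$, and the constant in the upper bound does not depend on $k$. The same holds for every smooth ring with nested stream surfaces whose short-wave growth rate exceeds half of its maximal rate of strain.
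\end{abstract}

\maketitle

\section{Introduction}

An ideal incompressible fluid filling $\R^3$ is governed by the Euler equations
\begin{equation}\label{euler}
\partial_tu+(u\cdot\nabla)u=-\nabla p,\qquad \nabla\cdot u=0 .
\end{equation}
A steady vortex ring is an axisymmetric solution which travels along its axis without change of form, with vorticity confined to a solid torus. In the moving frame, and in the cylindrical basis $\{e_r,e_\theta,e_z\}$, its velocity is
\[
\ub=\frac1r\big(-\partial_z\psi\,e_r+H(\psi)\,e_\theta+\partial_r\psi\,e_z\big).
\]
In the core, the stream function $\psi$ solves the Bragg--Hawthorne equation
\begin{equation}\label{BH}
-\frac1r\partial_r\Big(\frac1r\partial_r\psi\Big)-\frac1{r^2}\partial_z^2\psi=-B'(\psi)+\frac1{r^2}H(\psi)H'(\psi).
\end{equation}
The ring has swirl if $H\not\equiv0$, and its core is a Beltrami flow if $B'\equiv 0$.

Thin rings without swirl were constructed by Fraenkel \cite{Fr}. Turkington \cite{Tu} obtained rings with swirl by a variational method. Cao, Wan and Zhan \cite{CWZ} desingularized the circular filament, with prescribed speed and in several domains, by rings with $H(\psi)=\psi_+/\beta$ and cores of diameter $O(\beta)$. Further rings with swirl are found in \cite{Abe,RS}.

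It is natural to ask whether such rings persist when they are disturbed. For axisymmetric flows without swirl there are strong positive results; see \cite{AW,Ch,GJZ}. With swirl, Lifschitz and Hameiri \cite{LH} found instabilities of short wavelength, related to those of Leibovich and Stewartson \cite{LS} for vortex columns; see also \cite{FV}. These concern the linearized equations, and do not decide whether the disturbed flow remains smooth.

It has recently been shown that smooth solutions of \eqref{euler} can become singular. C\'ordoba and Mart\'inez-Zoroa \cite{CM} introduced a construction by successive layers for the forced equations, and Alp\"oge and Buckmaster \cite{AB} reached smooth forces. OpenAI \cite{O} obtained blow-up without force; see also Zheng \cite{Zhe} and Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. Axisymmetric singularities are due to Bang, Cheskidov and Hou \cite{BCH} and to Zhang \cite{Zha}. The result of \cite{Zha} is the closest to ours: any smooth axisymmetric flow without swirl blows up after the addition of a suitable swirl which is small in $L^\infty$.

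In this paper we show that a fixed vortex ring with swirl develops a singularity in its core under perturbations which are small together with any prescribed number of derivatives. The choice of norm is the main difficulty. In the Lipschitz norm, or in a weaker one, a wave of given gradient may be given an arbitrarily high frequency $\lambda$ at no cost. In $H^k$ the frequency costs a factor of about $\lambda^k$, which the flow has to repay by amplification, while $\lambda$ must exceed all the constants in the stability estimates for the waves already present.

We let the instability of the ring pay for four nested waves, and arrange that the fourth starts a cascade which pays for itself. There is an obstruction. If the third wave has strength $K$, the differential rotation of the core turns the fourth wave vector out of the unstable directions after a time of order $K$. The gain is therefore only $e^{cK}$, whereas the third wave in general costs $e^{CK}$. The first two waves serve to make the third one so brief that its cost is $e^{\eta K}$, with $\eta$ as small as we please.

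Several tools are borrowed. Plane waves on linear flows go back to Kelvin and to Craik and Criminale \cite{CC}. From \cite{O,Zhe} we take the amplification of a wave by a strong, slowly turning shear, the asymmetric profile which keeps the pressure Hessian bounded above, and the boundary value problem in time. The coercivity of that problem is the one in Brenier's least action principle \cite{Br}. Our weighted expansions follow the idea of Grenier \cite{Gr}. None of the blow-up theorems above is used: we give a complete construction of the cascade, based on the reproduction of an inflection point from one wave to the next.

Section 2 contains the statements. Section 3 treats waves along one trajectory, and Section 4 constructs the first four waves in the core of a ring. In Section 5 we turn waves into approximate solutions. Section 6 produces the singularity, and Section 7 deals with thin rings.

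\section{Main results}

We write $\Pi=\{(r,z):r>0\}$, $\nabla u=(\partial_ju_i)$ and $H^\infty=\bigcap_kH^k(\R^3)$. The symmetric part of $\nabla u$ is $\Def u$, and matrices carry the operator norm. The Leray projector is $\PP$, and $\|f\|=\|f\|_{L^2}+\|f\|_{L^\infty}$.

\begin{definition}
A \emph{regular ring} is a smooth axisymmetric steady solution $\ub$ of \eqref{euler} with the following properties.
\begin{itemize}
\item[(a)] $\ub+We_z\in H^\infty$ for some $W\in\R$.
\item[(b)] $\curl\ub$ is supported in the interior of a solid torus $\cT$, whose cross-section is a closed topological disc in $\Pi$ bounded by a level curve of $\psi$.
\item[(c)] In this disc $\psi$ has exactly one critical point, and it is nondegenerate.
\end{itemize}
\end{definition}

Let $D(t)$ be a path of trace-free $3\times3$ matrices. A \emph{wave} of $D$ is a solution $(\zeta,v)$, with $\zeta\neq0$ and $v\ne0$, of
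\begin{equation}\label{wave}
\zeta'=-D^T\zeta,\qquad v'=-Dv+2\,\frac{\zeta\cdot Dv}{|\zeta|^2}\,\zeta,\qquad \zeta\cdot v=0 .
\end{equation}
Take $D(t)=\nabla\ub(x(t))$, where $x(t)$ is a trajectory on a stream torus in $\cT$. In the cylindrical basis, \eqref{wave} then has periodic coefficients. If $\zeta$ is periodic in this basis, the equation for $v$ has two opposite Floquet exponents.

\begin{definition}
The \emph{short-wave growth rate} $\sigma(\ub)$ is the supremum of the real parts of these exponents, over all such trajectories and all periodic $\zeta$. The \emph{maximal rate of strain} is $\Sigma(\ub)=\|\Def\ub\|_{L^\infty}$.
\end{definition}

For an integer $k\ge3$, let $T_k(\delta)$ be the infimum of the lifespans of the smooth solutions of \eqref{euler} whose data satisfy
\begin{equation}\label{data}
u_0-\ub\in H^\infty,\qquad \nabla\cdot u_0=0,\qquad \|u_0-\ub\|_{H^k}\le\delta .
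\end{equation}
Our first result is a criterion for breakdown.

\begin{theorem}\label{thm1}
Let $\ub$ be a regular ring with $2\sigma(\ub)>\Sigma(\ub)$. Let $k\ge3$ and $0<\sigma'<\sigma(\ub)$. For all sufficiently small $\delta>0$ there is a smooth solution $u$ of \eqref{euler} on an interval $[0,T_*)$, with data satisfying \eqref{data}, which has the following properties:
\begin{itemize}
\item[(i)] $T_*\le \frac1{\sigma'}\log\frac1\delta$.
\item[(ii)] There are $t_j\to T_*$ and $x_j\in\supp(\curl\ub)$ with $|\curl u(t_j,x_j)|\to\infty$.
\item[(iii)] $\sup_{t<T_*}\|u(t)-\ub\|\to0$ as $\delta\to0$.
\end{itemize}
Moreover,
\begin{equation}\label{life}
0<\liminf_{\delta\to0}\frac{T_k(\delta)}{\log(1/\delta)}\le\limsup_{\delta\to0}\frac{T_k(\delta)}{\log(1/\delta)}\le\frac1{\sigma(\ub)} .
\end{equation}
\end{theorem}

Our second result shows that the criterion holds for the thin rings which desingularize the circular filament.

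\begin{theorem}\label{thm2}
There is $\varepsilon_0>0$ with the following property. Let $h\in C^\infty(\R)$ satisfy $h=0$ on $(-\infty,0]$, $0\le h'\le1$, and $h'=1$ on $[\varepsilon_0,\infty)$. For all sufficiently small $\beta>0$ there is a regular ring $\ub_\beta$ such that:
\begin{itemize}
\item[(i)] The torus $\cT$ lies within distance $3\beta$ of the circle $\{r=1,\,z=0\}$, and \eqref{BH} holds in it with $B'=0$ and $H=h/\beta$.
\item[(ii)] $\sigma(\ub_\beta)>\frac13\beta^{-2}$ and $\Sigma(\ub_\beta)<\frac25\beta^{-2}$.
\end{itemize}
Thus Theorem \ref{thm1} applies to $\ub_\beta$, and $T_k(\delta)\le3\beta^2\log\frac1\delta$ for every $k\ge 3$ and all $\delta\le\delta_0(h,\beta,k)$.
\end{theorem}

\begin{remark}
The ring does not depend on $k$. It is therefore a limit in $H^\infty$ of data which blow up inside its core.
\end{remark}

\begin{remark}
The choice $h(t)=t_+$ gives the Beltrami rings of \cite{CWZ}. Their velocity is only Lipschitz, and we round off the corner of $h$ so that loss of smoothness is meaningful. Our perturbations are not axisymmetric. We do not know whether axisymmetric ones can satisfy the same conclusions with a longer lifespan, or whether $\sigma(\ub)>0$ suffices in Theorem \ref{thm1}.
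\end{remark}

\section{Waves Along a Trajectory}

In this section $C$ denotes absolute constants. Solutions of $\kappa'=-D^T\kappa$ are called \emph{covectors} of $D$. For a wave we put $P=\zeta\times v$. We will see in Section 5 that adding a wave to a flow changes its gradient along the trajectory from $D$ to $D+v\otimes\zeta$.

Let $\Lambda\ge2$. A wave is \emph{$\Lambda$-tame} on an interval $J$ if $|J|$, $|D|$, $|\zeta|^{\pm1}$, $|v|$ and the propagator of the covector equation between any two times are bounded by $\Lambda$, and $|v(t')|\le\Lambda|v(t)|$ for $t'\le t$.

\begin{lemma}\label{tame}
Let $(\zeta,v)$ be $\Lambda$-tame. Every wave $(\zeta,\tilde v)$ of $D$ satisfies
\[
|\tilde v(t)|\le\Lambda^C\frac{|v(t)|}{|v(t')|}|\tilde v(t')|\qquad(t'\le t).
\]
If $|\tilde D-D|\le\varepsilon\le\Lambda^{-C}$, then the wave of $\tilde D$ with the same initial values as $(\zeta,v)$ satisfies $|\tilde\zeta-\zeta|\le\varepsilon\Lambda^C$ and $|\tilde v-v|\le\varepsilon\Lambda^C|v|$.
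\end{lemma}

\begin{proof}
Write $\tilde v=qv+v^\perp$ with $v^\perp\perp v$. Since $\det(\zeta,v,\tilde v)$ is constant, $|v^\perp(t)|\le\Lambda^C|\tilde v(t')|$. Also $|q'|\le C\Lambda|v^\perp|/|v|\le\Lambda^C|\tilde v(t')|/|v(t')|$. This proves the first claim. For the second, Duhamel's formula gives the bound on $\tilde\zeta$. The projection of $\tilde v$ onto $\zeta^\perp$ then solves the equation of $v$ up to an error $O(\varepsilon\Lambda^C)|\tilde v|$. We conclude by Duhamel's formula and the first claim.
\end{proof}

To a wave we attach the frame $e_1=v/|v|$, $e_3=\zeta/|\zeta|$, $e_2=e_3\times e_1$, the entries $B_{ij}=e_i\cdot De_j$, and the functions
\[
g=B_{31}=\frac{\zeta\cdot Dv}{|\zeta||v|},\qquad \iota=B_{21}=\frac{P\cdot Dv}{|\zeta||v|^2}.
\]
By \eqref{wave},
\begin{equation}\label{frame}
e_1'=-\iota e_2+ge_3,\qquad e_2'=\iota e_1+B_{32}e_3,\qquad e_3'=-ge_1-B_{32}e_2 .
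\end{equation}

\begin{definition}
Let $M\ge2$. A wave has an \emph{$M$-inflection} at $t_1$ if $|D|,|D'|,|D''|\le M$ on $[t_1-1/M,t_1]$, and at time $t_1$
\[
|\zeta||v|=1,\qquad \iota=0,\qquad|\iota'|\ge1/M,\qquad g\ge1/M .
\]
\end{definition}

The zeros of $\iota$ are the inflection points of the plane curve traced by the displacement of the wave in Lagrangian labels. We show that a strong wave with an inflection amplifies a new wave, which again has an inflection. We begin with the limiting equation.

\begin{lemma}\label{model}
There is $L\ge10$ with the following property. Put $X(s)=s^2-s^3/(3L)$. Up to a factor, the equation
\begin{equation}\label{lim}
(X^2a')'=(2-XX'')a,\qquad 0<s\le L/2,
\end{equation}
has exactly one nonzero solution which is bounded at $0$. It has no zeros, and $(1/a)''$ has a simple zero in $(1,L/2-1)$.
\end{lemma}

\begin{proof}
Put $\epsilon=1/(3L)$, $q=1/s$ and $Xa=s\,w(q)$. The equation becomes $w''=2(1-\epsilon/q)^{-2}w$. Up to a factor, one solution decays exponentially as $q\to\infty$, and all others grow exponentially. The decaying one has no zeros, and $r=-w'/w$ satisfies
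\[
r'=r^2-2(1-\epsilon/q)^{-2},\qquad \sqrt2\le r\le\sqrt2\,(1-\epsilon/q)^{-1}.
\]
Indeed, if either inequality failed, $r$ would later become negative or blow up. Now $1/a=s\phi(q)$ with $\phi=(1-\epsilon/q)/w$. Hence $(1/a)''=q^3\phi''$, and
\[
w\phi''=(1-\epsilon/q)(r'+r^2)+2\epsilon r/q^2-2\epsilon/q^3 .
\]
For $q=\epsilon^{1/3}z$, the right side tends to $2-2z^{-3}$ in $C^1_{\rm loc}(0,\infty)$ as $\epsilon\to0$. So for large $L$ there is a simple zero at $s=(3L)^{1/3}(1+o(1))$.
\end{proof}

We fix this $L$. Suppose that a wave $(\zeta_0,v_0)$ of $D_0$ has an $M$-inflection at $t_1$. Put $g_1=g(t_1)$ and $\iota_1=|\iota'(t_1)|$, and define for $K>0$
\begin{gather*}
\tau=\Big(\frac{g_1}{K\iota_1^2L^2}\Big)^{1/4},\qquad \alpha=\frac{\iota_1L\tau}{g_1},\qquad t_*=t_1-L\tau,\\
J=[t_*,t_*+L\tau/2],\qquad J_0=[t_*,t_*+\alpha^{1/4}\tau].
\end{gather*}
Then $Kg_1\alpha^2\tau^2=1$. If $K\ge M^C$, both $\tau$ and $\alpha$ lie in $[K^{-1/3},K^{-1/5}]$.

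\begin{proposition}\label{renew}
There is an absolute constant $C_1$ with the following property. Let $K\ge M^{C_1}$ and
\[
D=D_0+Kv_0\otimes\zeta_0+E,\qquad |E|+|E'|\le K^{-C_1}\ \text{ on } J .
\]
Then $D$ has a $K^C$-tame wave $(\zeta,v)$ on $J$ such that:
\begin{itemize}
\item[(i)] $|v|\le\exp(-K^{1/30})$ on $J_0$, and $\zeta\cdot Dv>0$ on $J\setminus J_0$.
\item[(ii)] At some time $t_1'\in J$ with $t_1'\ge t_*+\tau$, this wave has $|\zeta||v|=1$, $\iota=0$, $|\iota'|\ge1/K$ and $g\ge1/K$.
\end{itemize}
\end{proposition}

\begin{proof}
Assume first that $E=0$. We use components in the frame of $(\zeta_0,v_0)$, and $B,g,\iota$ refer to that wave. After reversing $e_2$ if necessary, $\iota'(t_1)<0$. Put
\[
t=t_*+\tau s,\qquad d=|t-t_*|+\tau,\qquad \varrho=(\alpha^2+X^2)^{1/2}.
\]
In this proof the constants in $O(\cdot)$ are at most $M^C$. For use in Section 4, Step 1 is carried out for all $s\le L/2$, negative values included, for which $M^Cd$ is small. There $X\ge0$, $X''\ge1$ and $|X'|\le2|s|X''$. Also $h_0:=|\zeta_0||v_0|=1+O(d)$ and $\iota=\frac12g_1\alpha X''(1+O(d))$.

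\emph{Step 1: reduction.} Let $\zeta$ be the covector with $\zeta(t_*)=e_2$. By \eqref{frame},
\begin{gather*}
\zeta_1'=-B_{11}\zeta_1-2\iota\zeta_2,\qquad \zeta_2'=(\iota-B_{12})\zeta_1-B_{22}\zeta_2,\\
\zeta_3'=-(Kh_0+g+B_{13})\zeta_1-(B_{23}+B_{32})\zeta_2-B_{33}\zeta_3 .
\end{gather*}
Since $\iota$ has a fixed sign, integration gives
\begin{equation}\label{zeta}
\zeta_1=-g_1\alpha\tau X'(1+O(d)),\quad \zeta_2=1+O(d),\quad \zeta_3=\frac X\alpha(1+O(d))+O(d).
\end{equation}
It follows that $|\zeta|=\varrho\alpha^{-1}(1+O(d))$, that $\zeta_1$ and $|\zeta|/K$ are $O(d)$, and that $|\zeta_1||\zeta|=O(d)(1+XX'')$.

Let $Z=|\zeta|^2v_3$. In the equation for $Z$ the terms containing $K$ cancel, and we find
\begin{align*}
Z'&=(B_{33}|\zeta|^2-2\zeta\cdot B\zeta)v_3-2(\zeta_1^2+\zeta_2^2)(Bv)_3+2\zeta_3\big(\zeta_1(Bv)_1+\zeta_2(Bv)_2\big),\\
v_1'&=-Kh_0\big(1-2\zeta_1^2/|\zeta|^2\big)v_3+O(|v|).
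\end{align*}
Eliminate $v_2$ by $\zeta\cdot v=0$, and put $a=v_1$, $Y=-Z/(g_1\tau)$. Then
\begin{equation}\label{sys}
a_s=\frac{1+O(d)}{\varrho^2}\,Y+O(\tau)a,\qquad
Y_s=\big[2-XX''+O(d)(1+XX'')\big]a+O(\tau)Y .
\end{equation}

\emph{Step 2: growth.} For $|s|\le1/10$, the ratio $R=Y/(\varrho a)$ satisfies
\begin{equation}\label{ric}
\varrho R_s=2-XX''-R^2-\varrho_sR+O(\tau)(1+R^2).
\end{equation}
Here $0\le XX''\le0.03$ and $|\varrho_s|\le0.21$. So the right side is at least $1/2$ for $0\le R\le1$, and at most $-R^2/3$ for $R\ge2$. Take any wave with
\begin{equation}\label{cone}
a>0,\quad 0\le R\le2\qquad\text{at } s=0 .
\end{equation}
Then $0\le R\le2$ on $[0,1/10]$, and $1\le R\le2$ on $[\alpha^{1/4},1/10]$. Since $a_s/a=(1+O(\tau))R/\varrho+O(\tau)$, we get
\[
a(s)\le \exp(-\alpha^{-1/4}/C)\,a(1/10)\qquad(0\le s\le\alpha^{1/4}).
\]
As $M^C\tau\to0$, the pair $(a,Y)/a(1/10)$ converges locally uniformly on $(0,L/2]$ along subsequences. Each limit of $a/a(1/10)$ solves \eqref{lim} and is bounded at $0$, so it is the solution in Lemma \ref{model}. Hence, for $C_1$ large, on all of $J$ we have $|Y|\le C\varrho a$ and $|v|=a(1+O(\tau))$, and $a$ is increasing up to a bounded factor. After normalization at any $s\in[1,L/2]$, the wave is thus $K^C$-tame and satisfies the first part of (i).

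For $s\ge\alpha^{1/4}$ we have $\zeta_3\ge\frac12\alpha^{-1/2}$, and
\[
\zeta\cdot Dv=Kh_0\zeta_1v_3+\zeta\cdot Bv=g_1|\zeta||v|\big(1+O(\alpha^{1/2})\big).
\]
This gives the rest of (i), and the bound on $g$ in (ii).

\emph{Step 3: the new inflection.} On $1\le s\le L/2$, to leading order in each component,
\[
\zeta=(-g_1\alpha\tau X',\,1,\,X/\alpha),\qquad v=\big(a,\ g_1\alpha\tau(Xa)_s,\ -g_1\alpha^2\tau a_s\big).
\]
Hence $\pm P=(-g_1\tau X(Xa)_s,\ Xa/\alpha,\ -a)$, with the sign given by the orientation of the frame. Since $P\cdot Dv=Kh_0v_3P_1+P\cdot Bv$, in the limit
\[
\pm\frac{P\cdot Dv}{g_1}= Xa_s(Xa)_s+\Big(\frac{XX''}2-1\Big)a^2=\frac12X^2a^3\,(1/a)_{ss},
\]
where we used \eqref{lim}. The convergence holds in $C^1$ with respect to $s$. Indeed, $a$, $Y$ and the rescaled components of $\zeta$ converge in $C^1$ by their equations, $\iota/(g_1\alpha)\to X''/2$ in $C^1$, and $B_s$ and $(h_0)_s$ are $O(\tau)$. By Lemma \ref{model}, the function $\iota$ of the new wave has a zero $t_1'$, at which its time derivative has size at least $g_1\alpha/(C\tau)\ge1/(CM)$. Normalizing $v$ there proves (ii).

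Finally, the covector propagator and all the scaling factors above are bounded by $K^C$. If $C_1$ is large, the term $E$ therefore changes the rescaled covector, the coefficients of \eqref{sys} and the quadratic form $P\cdot Dv/g_1$ by $O(1/K)$ in $C^1$. This does not affect the argument.
\end{proof}

\section{Waves in the Core of a Ring}

Let $\ub$ be as in Theorem \ref{thm1}, and fix $\sigma_-$ with $\Sigma(\ub)/2<\sigma_-<\sigma(\ub)$. Choose a trajectory and a Floquet wave with periodic $\zeta$ and exponent larger than $\sigma_-$. Let $\bar D(t)$ be $\nabla\ub$ along this trajectory. In this section subscripts number the waves, and $C_0$ denotes constants which depend only on the choices just made.

We use the roughness of exponential dichotomies \cite[Lecture 4]{Co} in the following form. Consider a periodic planar linear system whose exponents have real parts $\pm\sigma_1$, with $\sigma_1>\sigma_-$. Any system whose coefficients are uniformly close to it on $(-\infty,t_0]$ has a unique line of solutions which are bounded in the past. They satisfy
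\begin{equation}\label{decay}
|y(t')|\le Ce^{-\sigma_-(t-t')}|y(t)|\qquad(t'\le t),
\end{equation}
with a uniform constant. In particular this line is continuous under locally uniform convergence of the coefficients.

Let $\omega$ be the axial vector of $D-D^T$. We call $D$ \emph{Eulerian} if $\omega'=D\omega$, as is the case for $\bar D$. For a wave of such a $D$, the number $\gamma=\omega\cdot\zeta$ is constant, and \eqref{wave} gives
\begin{equation}\label{vort}
P'=DP+\gamma v,\qquad (\kappa\cdot P)'=\gamma\,\kappa\cdot v\quad\text{for every covector }\kappa .
\end{equation}
So $D+v\otimes\zeta$ is Eulerian, with axial vector $\omega+P$. If $\gamma\ne0$, its covectors are
\begin{equation}\label{newcov}
\kappa-\gamma^{-1}(\kappa\cdot P)\zeta ,
\end{equation}
and the product of \eqref{newcov} with $\omega+P$ equals $\omega\cdot\kappa$.

In the cylindrical basis, the monodromy of $b'=\bar Db$ fixes $\ub$ and $e_\theta$ and has determinant one. It is therefore $I+b_0\otimes n$, with $n$ normal and $b_0$ tangent to the stream torus. The periodic covectors are those orthogonal to $b_0$. Let $b(t)$ solve $b'=\bar Db$ with initial value $b_0$; if $b_0=0$, take instead any nonzero initial value orthogonal to our $\zeta$. Then $b$ and all covectors orthogonal to it are periodic, and every covector of $\bar D$ satisfies
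\begin{equation}\label{drift}
|\kappa(t)|\le C_0\big(|\kappa(0)|+|\kappa\cdot b|\,|t|\big).
\end{equation}
The Floquet wave has $\gamma\ne0$, for otherwise $P$ would grow at most linearly by \eqref{vort}. In particular $\curl\ub\ne0$ on our stream torus.

Now let $D$ be any Eulerian path with $Db=b'$, and consider waves with $\zeta\cdot b=0$. Adding such a wave preserves both properties of $D$. Put
\[
m=\frac{\zeta\times b}{|b|^2},\qquad G=-\frac{2b'}{|b|^2},\qquad P=am-\Omega b,\qquad\text{so that}\quad v=\frac{ab}{|b|^2}+\frac{\Omega m}{|m|^2}.
\]
Since $b\times m$ is a covector and $b\cdot m=0$, we have $m'=Dm-\nu'b$, where $\nu'=-G\cdot m-\gamma/|b|^2$. Thus \eqref{vort} becomes
\begin{equation}\label{scalar}
a'=\frac{\gamma\,\Omega}{|m|^2},\qquad \Omega'=(G\cdot m)\,a .
\end{equation}
By \eqref{newcov}, adding $\lambda$ times this wave changes the vector $\tilde m$ of another covector orthogonal to $b$ into
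\begin{equation}\label{shear}
\tilde m-\lambda\gamma^{-1}\det(b,\tilde m,m)\,a\,m .
\end{equation}
The determinant is constant in time.

Given $t_1$, normalize $\nu(t_1)=0$, and let $\kappa$ be the covector with $\kappa(t_1)=P(t_1)$. The products of $\kappa$ with $b$ and with $m+\nu b$ are constant. Therefore
\begin{equation}\label{kP}
\kappa\cdot P=(a|m|^2)(t_1)\,a+(\Omega|b|^2)(t_1)\,(\Omega+\nu a).
\end{equation}
Where $\Omega\ne0$, put $\Psi=a|m|^2/(\Omega|b|^2)-\nu$. Then
\begin{equation}\label{Psi}
(\kappa\cdot P)'=(\Omega|b|^2)(t_1)\,a'\,\big(\Psi(t_1)-\Psi\big),\qquad P\cdot Dv=\frac{\Omega^2|b|^2}{2|m|^2}\,\Psi' .
\end{equation}
The first formula follows from \eqref{scalar} and \eqref{kP}. The second follows from the first, because $(\kappa\cdot P)''=-2\gamma P\cdot Dv$ at $t_1$, and $t_1$ is arbitrary.

Let $(m_1,a_1,\Omega_1,\gamma_1)$ belong to the Floquet wave. Consider the first time at which $|a_1|$ reaches a given positive regular value. After a shift of time and normalizations, we may assume
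\[
a_1<1\ \text{ for }t<0,\qquad a_1(0)=1,\qquad \rho:=a_1'(0)>0,\qquad |b(0)|=|m_1(0)|=1 .
\]
Then $\gamma_1\Omega_1(0)=\rho$. For large $S$ we use the fast time $x=S\rho t$.

\begin{lemma}\label{flip}
Consider \eqref{scalar} with $\gamma=S\gamma_1+O(1)$ and $m=S(1-a_1)m_1+r_S$. Suppose that $r_S$ is bounded on each half-line $x\le x_0$, uniformly in $S$, and that $m\to\hat m(x)$ in $C^\infty_{\rm loc}(\R_x)$, where $\hat m$ has no zeros. Then for large $S$ there is a solution $(a,\Omega)$ such that:
\begin{itemize}
\item[(i)] $(Sa,\Omega)$ satisfies \eqref{decay} for $t\le-1$.
\item[(ii)] For some $x_2\ge1$ independent of $S$, and all $x\le-x_2$,
\[
C_0^{-1}\le\frac{|m|}{S\min(1,|t|)}\le C_0,\qquad |\Omega|+|a||m|\le C_0e^{\sigma_-t}.
\]
\item[(iii)] $\Omega\to\Omega_1(0)$ and $a\to\hat a(x):=\int_{-\infty}^x|\hat m|^{-2}$ in $C^\infty_{\rm loc}(\R_x)$.
\end{itemize}
\end{lemma}

\begin{proof}
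The bounds on $|m|$ hold because $1-a_1$ is comparable to $\min(1,|t|)$ for $t<0$. On $(-\infty,-d]$, with $d>0$, the system for $(y,\Omega)=(Sa,\Omega)$ converges uniformly to
\[
y'=\frac{\gamma_1\Omega}{(1-a_1)^2|m_1|^2},\qquad \Omega'=(1-a_1)(G\cdot m_1)y .
\]
This system has the solution $(a_1/(1-a_1),\Omega_1)$. Roughness gives solutions which converge to it and satisfy (i). For $t\ge-d$ and $x\le-x_2$, integration of \eqref{scalar} yields
\[
|a|\le \frac{C_0(1+\sup|\Omega|)}{S|t|},\qquad |\Omega'|\le C_0(1+\sup|\Omega|),
\]
with the supremum over that interval. Taking $d$ small proves (ii). Letting $S\to\infty$ and then $d\to0$ shows that $\Omega\to\Omega_1(0)$ at each fixed $x\le-x_2$. There we also have $|a|\le C_0/|x|$. In the variable $x$, the system converges to $a_x=\Omega/(\Omega_1(0)|\hat m|^2)$, $\Omega_x=0$. This gives (iii).
\end{proof}

\begin{proposition}\label{three}
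For every $\eta>0$ there are $t_1\in(0,1)$ and waves $(\zeta_i,v_i)$, $i=1,2,3$, on $(-\infty,t_1]$, of the paths
\[
\bar D,\qquad D_1=\bar D+v_1\otimes\zeta_1,\qquad D_2=D_1+v_2\otimes\zeta_2
\]
respectively, with $\zeta_i\cdot b=0$, $\gamma_i\neq0$ and the following properties:
\begin{itemize}
\item[(i)] The $|\zeta_i|^{\pm1}$ are bounded and the $v_i$ satisfy \eqref{decay}, with constants depending on $\eta$. The first wave is a multiple of the Floquet wave, and the angle between $\zeta_3$ and $\zeta_1$ is at most $\eta$ for $t\le-1$.
\item[(ii)] The third wave has an $M$-inflection at $t_1$ for some $M$.
\item[(iii)] The covector $\kappa$ of $D_2$ with $\kappa(t_1)=P_3(t_1)$ satisfies $\kappa\cdot P_3<1$ for $t<t_1$.
\item[(iv)] $\int_{-\infty}^{t_1}|\zeta_3||v_3|\,dt\le\eta$.
\end{itemize}
\end{proposition}

\begin{proof}
We choose first a large constant $c$ and then a large $S$. Let $\ell(t)$ be the vector $m$ of a covector of $\bar D$ orthogonal to $b$, such that $(-m_1(0),\ell(0))$ is an orthonormal basis of $b(0)^\perp$. We use coordinates in this basis.

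By \eqref{shear}, a suitable multiple of the Floquet wave turns $\ell$ into $\ell-Sa_1m_1$. This is our first wave. Then
\[
m_2=\ell+S(1-a_1)m_1
\]
belongs to a covector of $D_1$, and $\hat m_2=(x,1)$. Lemma \ref{flip} gives a wave with $\hat a_2=\arctan x+\pi/2$. A suitable multiple of it turns $cm_1$ into $cm_1+\frac2\pi a_2m_2$. This is our second wave. Now
\[
m=\Big(1-\frac2\pi a_2\Big)m_2-cm_1
\]
belongs to a covector of $D_2$. Since $a_2m_2$ is bounded, Lemma \ref{flip} applies again, with
\[
\hat m=(c-qx,\,-q),\qquad q=\frac2\pi\arctan x .
\]
It gives the third wave $(a,\Omega)$, and (i) follows.

We have $\nu_x\to-1/\Omega_1(0)$. Thus, up to an additive constant, $\Omega_1(0)\Psi$ converges in $C^\infty_{\rm loc}$ to
\[
\hat\Psi=\hat a|\hat m|^2+x,\qquad \hat\Psi_x=2+\hat a\,(|\hat m|^2)_x .
\]
Since $|x|-1\le qx\le|x|$, integration near $x=-c$ gives $\hat a(0)\ge1$ for large $c$. We examine four ranges of $x$.
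\begin{itemize}
\item On $[0,1/10]$ we have $(|\hat m|^2)_{xx}\le-c$ and $(|\hat m|^2)_x\le0$. So $\hat\Psi_{xx}\le-c$, and $\hat\Psi_x$ has a first zero $x_1\in(0,2/c]$, which is simple.
\item On $[-c/2,0]$ the function $|\hat m|$ is increasing, so $\hat\Psi_x>0$.
\item On $[-3c/2,-c/2]$ we have $\hat\Psi\le\hat a(0)(c/2+2)^2<\hat\Psi(0)$.
\item For $x\le-3c/2$ put $y=|x|-c$. Then $(y-1)^2\le|\hat m|^2\le y^2+1$ and $\hat a\le1/(y-1)$. Hence $\hat\Psi\le y+2+x<0$.
\end{itemize}
Therefore $\hat\Psi<\hat\Psi(x_1)$ for $x<x_1$.

For large $S$, the function $\Psi$ has a nondegenerate critical point $t_1$ with $S\rho t_1\to x_1$. By \eqref{Psi}, it is a simple zero of $\iota$. Next,
\[
\zeta\cdot D_2v=a\,\frac{\zeta\cdot b'}{|b|^2}+\Omega\,\frac{\det(b,m,m')}{|m|^2}.
\]
At $t_1$ the first term is bounded. The second is of order $S$, because $\det(\hat m,\hat m_x)=-2c/\pi+O(1)$ at $x_1$. So $g(t_1)\ne0$. Multiplying $v$ by a constant of the right sign and size gives (ii).

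We check (iii) and (iv) before this normalization, when $|P(t_1)|\ge (a|m|)(t_1)\ge c/2$ and $a(t_1)\ge1/2$. For $x\le-x_2$ we have $|\nu|\le C_0S|t|$. So Lemma \ref{flip}(ii) gives $|\Omega+\nu a|\le C_0$ and $|a|\le C_0/x_2$ there. If $c$ is large and $x_2$ is increased, \eqref{kP} yields $\kappa\cdot P<|P(t_1)|^2$ for $x\le-x_2$. Between $x=-x_2$ and $t_1$, the function $\kappa\cdot P$ is strictly increasing, by \eqref{Psi} and the properties of $\hat\Psi$. This proves (iii). Finally $\int_{-\infty}^{t_1}|P|\,dt\le C_0+o(1)$ as $S\to\infty$, which gives (iv) for large $c$.
\end{proof}

It remains to show that the wave amplified at this inflection can itself be produced by the instability of the ring.

\begin{proposition}\label{four}
There is $\eta_1>0$, independent of $\eta$, with the following property. Let $\eta\le\eta_1$, let $K$ be large, and let $D=D_2+Kv_3\otimes\zeta_3$. The wave $(\zeta,v)$ of Proposition \ref{renew} can be chosen to be $K^C$-tame on $[-\eta_1K,\sup J]$, with
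\[
|v(t)|\le e^{\sigma_-t}\exp(-K^{1/40})\qquad\text{for }-\eta_1K\le t\le\sup J_0 .
\]
\end{proposition}

\begin{proof}
By \eqref{newcov}, the covector in Proposition \ref{renew} is
\[
\zeta=\kappa_K+K\mu_K\zeta_3,\qquad \mu_K(t)=\int_t^{t_*}\kappa_K\cdot v_3,
\]
where $\kappa_K$ is the covector of $D_2$ with $\kappa_K(t_*)=e_2$. As $K\to\infty$, we have $(\kappa_K,\mu_K)\to\pm(\kappa,\mu)$ with $\mu=(1-\kappa\cdot P_3)/\gamma_3$, uniformly in the case of $\mu_K$. By Proposition \ref{three}, $\mu$ has a triple zero at $t_1$ and no earlier zero.

\emph{The distant past.} Let $T_1$ be large, independently of $K$. For $t\le-T_1$ we have $|\gamma_3|\le C_0|\zeta_3|$, so $|\mu\zeta_3|\ge1/C_0$. Also $|\kappa_K\cdot b|\le C_0$. Hence \eqref{newcov} and \eqref{drift} give $|\kappa_K(t)|\le C(\eta)+C_0|t|$. On $[-\eta_1K,-T_1]$, the angle between the lines of $\zeta$ and $\zeta_1$ is therefore at most $\eta+C_0\eta_1+o(1)$. The term $Kv_3\otimes\zeta_3$ enters \eqref{wave} only through
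\[
K(\zeta_3\cdot v)\,v_3=-\frac{\kappa_K\cdot v}{\mu_K}\,v_3=O\big(|t|e^{\sigma_-t}\big)|v| .
\]
So, for small $\eta_1$ and large $T_1$, the projection of $v$ onto $\zeta_1^\perp$ solves a system which is uniformly close to the Floquet system. Extend it to $t<-\eta_1K$ by the Floquet coefficients, and let $v$ be the solution satisfying \eqref{decay}.

On compact subsets of $(-\infty,t_1)$, the equation for $v$ converges to the equation of $v_3$ with the extra term $(\kappa\cdot v)v_3/\mu$. Since $\mu'=-\kappa\cdot v_3$, this limit is solved by $v_3/\mu$, which is bounded in the past. So $v\to v_3/\mu$ after normalization.

\emph{The approach to $J$.} We use the notation of \eqref{sys}, and put $Q=Y/(aX|X'|)$ for $s\le-1/10$. Fix a small $d_0>0$. At $t=t_1-d_0$ we may take $a>0$, and for large $K$
\[
a'/a=3/d_0+O(1),\qquad |X'|/X=(3+o(1))\tau/d_0 .
\]
Hence $Q=1+O(d_0)$ at that time. For $s\le-1/10$ we have $X'^2\ge1/25$ and $XX''\le\frac23X'^2$, and \eqref{sys} gives
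\[
X|X'|\,Q_s=2+(1-Q)(QX'^2-XX'')+O(d_0)X'^2(1+Q^2).
\]
The right side is positive at $Q=3/4$ and negative at $Q=10$. Thus $3/4\le Q\le10$ up to $s=-1/10$. On this range $a$ is increasing and comparable to $|v|$. On $[-1/10,0]$, equation \eqref{ric} keeps $R$ positive and bounded, and brings it below $2$, because $\int ds/\varrho\to\infty$. So \eqref{cone} holds, and the proof of Proposition \ref{renew} applies to this wave. The stated bounds follow from Proposition \ref{renew}(i), the growth of $a$ and \eqref{decay}.
\end{proof}

\section{Approximate Solutions}

We consider divergence-free fields $u$ on $I\times\R^3$, where $I=[t_-,t_+]$, with $u-\ub\in C^\infty(I;H^\infty)$. Let $\Phi$ be the flow of $u$, and put
\[
D_t=\partial_t+u\cdot\nabla,\qquad \cR[u]=\PP D_tu,\qquad \cH[u]=-\nabla D_tu .
\]
For an exact solution, $\cR=0$ and $\cH$ is the Hessian of the pressure. Inequalities for $\cH$ refer to its quadratic form. Along a trajectory, $D=\nabla u$ satisfies
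\begin{equation}\label{DH}
D'=-D^2-\cH .
\end{equation}

We write $\partial^j$ for the space-time derivatives of order $j$. We say that $u$ is \emph{$\Lambda$-bounded to order $n$} if $|I|\le\Lambda$ and $\|\partial^j(u-\ub)(t)\|\le\Lambda^{j+1}$ for $j\le n$ and $t\in I$. Bounds on $\nabla\Phi$ refer to the flow between any two times. Exponents $C$ are absolute, and exponents $C_j$ depend only on the orders involved. We always take $\Lambda$ large in terms of these orders, $\ub$ and the fixed cut-off functions. There are two situations.

\begin{itemize}
\item[(A)] We have $t_+\le1$ and $\int_{t'}^t\|\Def u\|_{L^\infty}\le\Sigma(\ub)(t-t')+\log\Lambda$ for $t'\le t$. There are a fixed $\chi_0\in C_c^\infty(\R^3)$ and an open set $\mathcal U\supset\supp\chi_0$ such that $|\nabla\Phi|\le\Lambda$ on the trajectories starting in $\mathcal U$. The support of $\curl u$ lies in a compact union $\cK$ of trajectories starting in $\{\chi_0=1\}$. We put $\varpi(t)=e^{\Sigma(\ub)t}$.
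\item[(B)] We have $\Lambda^{-1}\le|I|\le1$, and $|\nabla\Phi|\le\Lambda$ and $\cH[u]\le2|I|^{-2}$ everywhere. We put $\varpi=1$.
\end{itemize}
Where $|\nabla\Phi|\le\Lambda$, differentiation of the flow equation and Duhamel's formula bound the derivatives of order $j\ge1$ of $\Phi$ and of its inverse by $\Lambda^{Cj}$.

Let $\mathcal M$ be the class of fields with $\|\partial^jf(t)\|\le\Lambda^{C_j}\varpi(t)$, whose curl, in case (A), is supported in $\cK$. In the statements about such classes, each bound in the conclusion uses only finitely many of the bounds on $u$ and on the data.

\begin{lemma}\label{solve}
Suppose that \textup{(A)} or \textup{(B)} holds. For every $f\in\mathcal M$ there is a divergence-free $w\in\mathcal M$ with
\begin{equation}\label{lin}
D_tw+w\cdot\nabla u+\nabla q=f .
\end{equation}
In case \textup{(A)}, $w(t_-)=0$.
\end{lemma}

\begin{proof}
(A) Solve the Cauchy problem with zero data. By the vorticity equation, $\curl w$ is supported in $\cK$. Let $Z_1,Z_2,Z_3$ be the vector fields $\chi_0\partial_i$ transported by the flow. They commute with $D_t$. Let $E_j^2$ be the sum of $\|Z^\mu w\|_{L^2}^2$ over all words $\mu$ of length at most $j$. The $Z_i$ span $\R^3$ on $\cK$, and $\Delta q=\nabla\cdot(f-2w\cdot\nabla u)$. Therefore
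\[
\|w\|_{H^j}\lesssim\|w\|_{L^2}+\|\curl w\|_{H^{j-1}}\le\Lambda^{C_j}E_j,\qquad \|\nabla q\|_{H^j}\le\Lambda^{C_j}(E_j+\|f\|_{H^j}).
\]
For $|\mu|=j\ge1$ we have $\|\nabla\cdot Z^\mu w\|_{L^2}\le\Lambda^{C_j}E_j$. The $L^2$ norms of $Z^\mu q$ and $[Z^\mu,\nabla]q$ are at most $\Lambda^{C_j}\|\nabla q\|_{H^{j-1}}$. Apply $Z^\mu$ to \eqref{lin}, multiply by $Z^\mu w$ and integrate the pressure term by parts. With $E_{-1}=0$, this gives
\[
E_j'\le\|\Def u\|_{L^\infty}E_j+\Lambda^{C_j}\big(E_{j-1}+\|f\|_{H^j}\big).
\]
By induction, $E_j\le\Lambda^{C_j}\varpi$. The equation gives the time derivatives.

(B) We look for $w=D_t\xi-\xi\cdot\nabla u$ with $\nabla\cdot\xi=0$. Then $\nabla\cdot w=0$, and \eqref{lin} reads $D_t^2\xi+\cH\xi+\nabla q=f$. In Lagrangian labels write $\xi=Fz$ with $F=\nabla\Phi$. The constraint becomes $\nabla\cdot z=0$, and the weak form is
\[
\iint\big[(Fz)_t\cdot(Fy)_t-\cH Fz\cdot Fy\big]=-\iint f\cdot Fy
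\]
for all divergence-free $y\in H^1_0(I;L^2)$. Since $2<\pi^2$, Poincar\'e's inequality in time shows that this form is coercive, with constant $\Lambda^{-C}$. The Lax--Milgram theorem gives $z$. The space of test fields is invariant under translations of the labels. So difference quotients bound each label derivative of $z$ in $H^1(I;L^2)$ by $\Lambda^C$ times the same derivative of $F^Tf$ and the commutator terms, which contain only lower derivatives of $z$. Finally, $\PP F^TF$ is coercive on divergence-free fields. Hence the equation expresses $z_{tt}$ through $z$, $z_t$ and $f$, which gives the time derivatives.
\end{proof}

In case (B), a small residual can be made much smaller.

\begin{lemma}\label{corr}
For every $k$ there is $n(k)$, nondecreasing in $k$, with the following property. Let $u$ be $\Lambda$-bounded to order $n(k)$ and satisfy \textup{(B)}, with $\cH[u]\le|I|^{-2}$ and $\|\cR[u]\|_{L^2}\le\Lambda^{-n(k)}$. Let $n'$ be given, and let $\Lambda\ge\Lambda_0(k,n')$. Then, on $I$ shortened by $\Lambda^{-2}$ at each end, there is $\tilde u$ which is $\Lambda^C$-bounded to order $n'$ and satisfies
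\[
\|\partial^j(\tilde u-u)\|\le\Lambda^{-k}\quad(j\le k),\qquad \|\cR[\tilde u]\|_{L^2}\le\Lambda^{-n'} .
\]
If $k\ge C$, the flow of $\tilde u$ is within $\Lambda^{2-k}$ of $\Phi$, and its gradient is at most $2\Lambda$.
\end{lemma}

\begin{proof}
Let $n=n(k)$ be large and even. Convolve $u-\ub$ in space and time, at scale $\Lambda^{-2}$, with a compactly supported kernel whose moments of orders $1,\dots,n/2$ vanish. This gives a field $u^\flat$ with
\[
\|\partial^j(u^\flat-u)\|\lesssim\Lambda^{j+1-n/2}\quad(j\le n/2),\qquad \|\partial^j(u^\flat-\ub)\|\lesssim_j\Lambda^{2j+1}\quad(\text{all }j).
\]
By interpolation, $\|\partial^j\cR[u^\flat]\|\lesssim_j\Lambda^{C+2j-n/4}$ for all $j$. By Duhamel's formula, $u^\flat$ satisfies (B) with $2\Lambda$ in place of $\Lambda$.

Fix a sufficiently large absolute power $\Lambda_1$ of $\Lambda$. Say that a field has size $A$ if, in the labels of $u^\flat$, its derivatives of each order $j$ are $\lesssim_jA\Lambda_1^j$. The loss $\Lambda^C$ per derivative in part (B) of the last proof is absorbed by $\Lambda_1$. So the solution operator $\mathcal S$ constructed there multiplies sizes by at most $\Lambda_1^C$. If $w,\tilde w$ have sizes $A,\tilde A$, then $w\cdot\nabla\tilde w$ has size $\Lambda_1^CA\tilde A$. Put $w_0=0$ and $w_{i+1}=-\mathcal S(\cR[u^\flat]+w_i\cdot\nabla w_i)$. Then
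\[
\cR[u^\flat+w_{i+1}]=\PP(w_{i+1}\cdot\nabla w_{i+1}-w_i\cdot\nabla w_i).
\]
For large $n$, the difference $w_{i+1}-w_i$ has size $\Lambda^{-n/5-i}$. After finitely many steps, $\tilde u=u^\flat+w_i$ has the required properties. The last statement follows from Duhamel's formula.
\end{proof}

We now add a localized wave to a flow.

\begin{lemma}\label{add}
For every $n\ge3$ there are $n'$ and $Q$ with the following property. Let $u$ be $\Lambda$-bounded to order $n'$, and let $\lambda\ge\Lambda^Q$. Let $x(t)$ be a trajectory, and let $(\zeta,v)$ be a $\Lambda$-tame wave of $D=\nabla u(t,x(t))$ on $J=[t_*,t_+]\subset I$. Assume one of the following:
\begin{itemize}
\item \textup{(A)} holds, $J=I$, $|v|^2\le\Lambda\varpi$, and $\cK$ contains the trajectories starting within $\Lambda^{-1}$ of $x(t_-)$.
\item \textup{(B)} holds, and $|v|\le\lambda^{-n}$ on $[t_*,t_*+\Lambda^{-1}]$.
\end{itemize}
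Put $v=0$ for $t<t_*$. Then there is a field $u^+$ on $I$ such that:
\begin{itemize}
\item[(i)] $\|\cR[u^+]-\cR[u]\|_{L^2}\le\lambda^{-n}$.
\item[(ii)] $\|\partial^j(u^+-u)(t)\|\le\lambda^{j-1/2}|v(t)|+\lambda^{-1}$ for $j\le n$. In case \textup{(A)}, the spatial derivatives at $t_-$ obey this bound without the last term, and $\curl u^+$ is supported in $\cK$.
\item[(iii)] $|\nabla(u^+-u)|\le2|\zeta||v|+\lambda^{-1/2}$, and the first term is absent at distance more than $\Lambda^{-1}$ from $x(t)$.
\item[(iv)] If $\varepsilon\ge0$, then $\cH[u^+]\le\cH[u]+2\varepsilon+\Lambda^{-1}$ at every time at which $\zeta\cdot Dv\ge-\varepsilon$.
\item[(v)] Along a trajectory of $u^+$ within $\lambda^{-1/2}$ of $x(t)$, the matrix $\nabla u^+$ differs from $D+v\otimes\zeta$ by at most $\lambda^{-1/2}$ in $C^1(J)$.
\item[(vi)] The flow of $u^+$ has gradient at most $\Lambda^C$. In case \textup{(A)} this holds on the trajectories starting in $\mathcal U$ at distance at least $\Lambda^{-1}$ from its boundary.
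\end{itemize}
\end{lemma}

\begin{proof}
\emph{The leading term.} Let $\rho_0$ be a sufficiently large negative absolute power of $\Lambda$. Let $\varphi$ solve $D_t\varphi=0$, with $\varphi=\zeta(t_*)\cdot(x-x(t_*))$ at time $t_*$. On the tube of trajectories starting in $B_{\rho_0}(x(t_*))$, let $(\nabla\varphi,V)$ be the wave with $V=v(t_*)$ at time $t_*$. By Lemma \ref{tame},
\[
|\nabla\varphi-\zeta|\le\rho_0\Lambda^C,\qquad |V-v|\le\rho_0\Lambda^C|v| .
\]
Let $\chi$, with values in $[0,1]$, be a transported cut-off supported in this tube and equal to $1$ near $x(t)$. Let $f$ be smooth, odd and $2\pi$-periodic, with
\[
f'(0)=1,\qquad -\rho_0\le f'\le1,\qquad |f^{(j)}|\lesssim_j\rho_0^{-j}.
\]
Put $F_1(t,x,y)=\chi Vf(y)$. In case (B), we also multiply $F_1$ by a function of $t$ which rises from $0$ to $1$ inside $(t_*,t_*+\Lambda^{-1})$. The derivative of this function contributes $O(\lambda^{-n-1}\Lambda^C)$ to the residual, and we ignore it below.

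\emph{The expansion.} Let $\mathcal O$ be the class of profiles $F(t,x,y)$ which are supported in the tube, are periodic in $y$ with mean zero, and whose derivatives of order $j$ are at most $\Lambda^{C_j}|v(t)|$. Given $N\in\mathcal O$, the problem
\begin{equation}\label{prof}
D_tF+F\cdot\nabla u+\nabla\varphi\,\partial_y\pi=N,\qquad F\cdot\nabla\varphi=0,\qquad F(t_*)=0
\end{equation}
is the equation for $v$ in \eqref{wave} with a source, along each trajectory. Lemma \ref{tame} and Duhamel's formula, applied also to the label derivatives, give $F,\pi\in\mathcal O$. In the same way $F_1\in\mathcal O$. For $F\in\mathcal O$ with $F\cdot\nabla\varphi=0$, put $\epsilon=1/\lambda$ and
\[
A=-\frac{\nabla\varphi\times\partial_y^{-1}F}{|\nabla\varphi|^2},\qquad F^\sharp=F+\epsilon\curl_xA .
\]
At $y=\lambda\varphi$ we have $F^\sharp=\curl(\epsilon A)$, so this field is divergence-free. We take $u^+=u+U$, with pressure increment $q$, where
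\[
U=\sum_{j=1}^{n+1}\epsilon^jF_j^\sharp+\sum_{j=2}^{n+1}\epsilon^jw_j,\qquad q=\sum_{j=1}^{n+1}\epsilon^{j+1}\pi_j+\sum_{j=2}^{n+1}\epsilon^jq_j,\qquad y=\lambda\varphi .
\]
Note that $U\cdot\nabla\varphi=O(\epsilon^2)$. Hence the coefficient of $\epsilon$ in $D_tU+U\cdot\nabla u+U\cdot\nabla U+\nabla q$ vanishes for a suitable $\pi_1$. For $2\le j\le n+1$, the coefficient of $\epsilon^j$ is
\[
\big[D_tw_j+w_j\cdot\nabla u+\nabla q_j\big]+\big[D_tF_j+F_j\cdot\nabla u+\nabla\varphi\,\partial_y\pi_j\big]+(w_j\cdot\nabla\varphi)\partial_yF_1+N_j,
\]
where $N_j$ involves only indices smaller than $j$.

The mean of $N_j$ in $y$ lies in $\mathcal M$. Indeed, it consists of means of products of two profiles, which are controlled by $|v|^2\le\Lambda^2\varpi$, and of the symmetric sum $\sum_{i+l=j}w_i\cdot\nabla w_l$, which is curl-free wherever all the $w_i$ are. The remaining part of $N_j$ lies in $\mathcal O$. We find first $w_j\in\mathcal M$ by Lemma \ref{solve}, and then $F_j,\pi_j\in\mathcal O$ by \eqref{prof}. In case (B) all profiles vanish near $t_*$, and we extend them by zero. Taking $Q$ larger than the finitely many exponents that occur gives (i)--(iii).

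\emph{The remaining properties.} Up to errors $O(\epsilon\Lambda^C)$, we have
\[
\nabla U=\chi f'(\lambda\varphi)\,V\otimes\nabla\varphi,\qquad
\cH[u^+]-\cH[u]=-2\chi f'(\lambda\varphi)\,\big(\nabla\varphi\cdot(\nabla u)V\big)\frac{\nabla\varphi\otimes\nabla\varphi}{|\nabla\varphi|^2}.
\]
Since $-\rho_0\le f'\le1$, this gives (iv). On the trajectory of $u^+$ through $x(t_*)$, the phase $\lambda\varphi$ starts at $0$ and has derivative $\lambda U\cdot\nabla\varphi=O(\epsilon\Lambda^C)$. So the two formulas hold there with $\chi f'=1$, and \eqref{DH} and \eqref{wave} give (v).

In the labels of $u$ at time $t_*$, the flow of $u^+$ is generated by a field of size $O(\epsilon\Lambda^C)$. Its gradient is $z\otimes\zeta(t_*)+O(\epsilon\Lambda^C)$, where $|z|\le\Lambda^C$ and $z\cdot\zeta(t_*)=0$. The product of any two such rank-one matrices is zero. Duhamel's formula now gives (vi).
\end{proof}

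\section{Formation of the Singularity}

We call $(u,I,\Lambda)$ a \emph{stage of level $k$} if the following hold.
\begin{itemize}
\item[(S1)] The field $u$ satisfies the hypotheses of Lemma \ref{corr}.
\item[(S2)] Along some trajectory $x(t)$, the matrix $\nabla u$ has the form required in Proposition \ref{renew}, with $|E|+|E'|\le\frac12K^{-C_1}$ and $(\log\Lambda)^{100}\le K\le\Lambda$. The interval $J$ lies in $I$, at distance at least $\Lambda^{-1}$ from its ends.
\end{itemize}

\begin{proposition}\label{cascade}
There is an absolute $k_0$ with the following property. Let $(u,I,\Lambda)$ be a stage of level $k\ge k_0$, with $\Lambda\ge\Lambda_0(k)$ and $\cH[u]\le|I|^{-2}-1$. Put $t_0=t_-+\Lambda^{-1}$. Then there is a smooth solution $u^\infty$ of \eqref{euler} on an interval $[t_0,t_\infty)$, with $t_\infty\in J$ and $u^\infty-\ub\in H^\infty$, such that
\[
\|(u^\infty-u)(t_0)\|_{H^k}\lesssim_k\Lambda^{-k},\qquad \sup_t\|u^\infty-u\|\le\Lambda^{-1}.
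\]
As $t\to t_\infty$, its vorticity is unbounded at points within $\Lambda^{-1}$ of $x(t)$.
\end{proposition}

\begin{proof}
We first pass from one stage to the next. Replace $u$ by the field $\tilde u$ of Lemma \ref{corr}, with $n'$ chosen below. Along the trajectory, the gradient changes by at most $\Lambda^{C-k}\le\frac12K^{-C_1}$ in $C^1$. So Proposition \ref{renew} gives a wave $(\zeta,v)$ of $\nabla\tilde u$ on $J$. It has an $M'$-inflection at $t_1'$, where $M'\ge\Lambda$ is an absolute power of $\Lambda$. Put $K'=M'^{C_1}$. The wave $(\zeta,K'v)$ is $\Lambda^C$-tame, and on $J_0$
\[
|K'v|\le K'\exp\big(-(\log\Lambda)^3\big).
\]
This is smaller than any fixed power of $\Lambda^{-1}$, and $|J_0|\ge\Lambda^{-1}$.

Apply Lemma \ref{add} in case (B) to this wave, on $I'=[t_-+\Lambda^{-2},\sup J]$, with $\Lambda^C$ in place of $\Lambda$ and $n=n(k+1)+1$. Take $\lambda=\Lambda^{Q'}$, with $Q'$ large in terms of $k$. Choose $n'$ in Lemma \ref{corr} larger than $nQ'$ and than the order required in Lemma \ref{add}. Then $(u^+,I',\lambda)$ is a stage of level $k+1$, and hence also of level $k$. Indeed, (S1) follows from (i), (ii), (vi) of Lemma \ref{add} and from
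\[
\cH[u^+]\le\cH[u]+2\Lambda^{-1}.
\]
This inequality is a consequence of Lemma \ref{add}(iv) and Proposition \ref{renew}(i). Property (S2) holds with $M'$ and $K'$ by Lemma \ref{add}(v). The new interval $J'$ lies in the interior of $J$. Moreover $\|u^+-u\|\le2\Lambda^{-k}$ on $I'$, and
\begin{equation}\label{incr}
\|\partial^j(u^+-u)(t)\|\le2\Lambda^{-k}\qquad(j\le k,\ t\le\inf J).
\end{equation}

Now iterate. The numbers $\Lambda_i$ satisfy $\Lambda_{i+1}\ge\Lambda_i^2$, so the increments of $\cH$ have sum less than $1$. We raise the level $k_i$ by one whenever $\Lambda_i$ is large enough for the next level. Thus $k_i\to\infty$. The nested intervals $J_i$ shrink to a point $t_\infty$, and their left ends $t_i$ increase to it. By \eqref{incr}, the fields converge with all derivatives on compact subintervals of $[t_0,t_\infty)$. Their residuals tend to zero, so the limit solves \eqref{euler}.

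At time $t_i$, on its distinguished trajectory, the field of stage $i$ has vorticity of size at least $K_i/2$, by (S2). By \eqref{incr}, all later changes at that time are small in $C^1$. Since $K_i\to\infty$, the vorticity is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $\sigma_-$ as in Section 4 and $\varepsilon\in(0,1)$ with $\sigma_--3\varepsilon>\sigma'$. We let $K\to\infty$ and put $T=\eta_1K$.

\emph{Step 1: parameters.} Put $\lambda_4=e^{\varepsilon T/k}$. Let $N=N(\ub,k)$ be the constant in \eqref{stab} below. Fix $k_1\ge\max(k,k_0)$ with
\[
\lambda_4^{-k_1}\le e^{-(N+\sigma_-+1)T},
\]
and fix $n_4$ much larger than $k_1$ and $n(k_1)$. For $i=4,3,2,1$, let $n_i'$ and $Q_i\ge2$ be given by Lemma \ref{add} for $n=n_i$, and put
\[
\Lambda_i=\lambda_i^{1/Q_i},\qquad \lambda_{i-1}=\Lambda_i,\qquad n_{i-1}=\max(n_i',\lceil Q_in_i\rceil).
\]
All the $\lambda_i$ and $\Lambda_i$ are exponentially large in $K$, and none depends on $\eta$. We now choose
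\[
\eta=\frac{\varepsilon\eta_1}{3kQ_4},\qquad\text{so that}\quad 3\eta K=\log\Lambda_4 .
\]
Take the waves of Propositions \ref{three} and \ref{four}, and call the last one $(\zeta_4,v_4)$. It has an $M$-inflection, with $M$ a fixed power of $K$. Let $K_4$ be a fixed power of $K$ which exceeds $M^{C_1}$ and $(\log\lambda_4)^{100}$. On $I=[-T,\sup J]$, the four waves
\begin{equation}\label{list}
(\zeta_1,v_1),\qquad(\zeta_2,v_2),\qquad(\zeta_3,Kv_3),\qquad(\zeta_4,K_4v_4)
\end{equation}
are $K^C$-tame, and their amplitudes are at most $K^Ce^{\sigma_-t}$.

\emph{Step 2: the first four waves.} Starting from $u^{(0)}=\ub$, we construct $u^{(i)}$ from $u^{(i-1)}$ by Lemma \ref{add} in case (A), with parameters $n_i$, $\Lambda_i$, $\lambda_i$. By part (v) of that lemma and by Lemma \ref{tame}, the actual gradients and waves along the distinguished trajectory agree with those of \eqref{list} up to errors which are exponentially small in $K$. For the amplitudes these errors are relative.

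We check the hypotheses. The bound $|v|^2\le\Lambda_i\varpi$ holds because $2\sigma_->\Sigma(\ub)$. By Lemma \ref{add}(iii) and Proposition \ref{three}(i), the integral $\int_I\|\nabla(u^{(i)}-\ub)\|_{L^\infty}$ is bounded independently of $K$ for $i\le2$. By Proposition \ref{three}(iv),
\[
\int_I\|\nabla(u^{(3)}-\ub)\|_{L^\infty}\,dt\le3\eta K=\log\Lambda_4 .
\]
This gives the bound on the strain in (A).

The meridional flow of $\ub$ in $\cT$ is Hamiltonian with a nondegenerate centre. In smooth area-preserving coordinates it is therefore a rotation, with angular velocity depending smoothly on the squared radius; see \cite{CV} for a neighbourhood of the centre. Integrating the equation for $\theta$, we find that the flow of $\ub$ has gradient $O(T^2)$ in $\cT$. Lemma \ref{add}(vi) then provides the flow bounds on a set which shrinks by $o(1)$ at each step.

For the supports, fix solid tori bounded by stream surfaces, and a cut-off $\chi_0$ supported in the interior of $\cT$, such that
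\[
\supp(\curl\ub)\Subset\cT_1\Subset\dots\Subset\cT_4\subset\{\chi_0=1\}.
\]
At step $i$, let $\cK$ consist of the trajectories starting in $\cT_i$. By Lemma \ref{add}(ii), $\psi$ changes by $o(1)$ along these trajectories. So $\cK$ contains the support of $\curl u^{(i-1)}$.

The result is a field $u^{(4)}$ which is $\lambda_4$-bounded to order $n_4$, with
\begin{equation}\label{u4}
\|\cR[u^{(4)}]\|_{L^2}\le4\lambda_4^{-n_4},\qquad \|u^{(4)}(-T)-\ub\|_{H^k}\le K^Ce^{-(\sigma_--\varepsilon)T},
\end{equation}
and $\sup_I\|u^{(4)}-\ub\|\to0$.

\emph{Step 3: the cascade.} We claim that $(u^{(4)},J,\lambda_4)$ is a stage of level $k_1$. On $J$, the quantity $\zeta\cdot Dv$ is bounded for the first two waves. It is positive for the third, since $g(t_1)>0$. It is at least $-1$ for the fourth, by Proposition \ref{renew}(i). So Lemma \ref{add}(iv) bounds $\cH[u^{(4)}]$ from above on $J$, independently of $K$, while $|J|\to0$.

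The gradient of the flow is at most $\lambda_4$ on $J$. For trajectories in $\cT_4$ this is Lemma \ref{add}(vi), and along all others $\nabla u^{(4)}$ is bounded. Property (S2) follows from the choice of $K_4$. Proposition \ref{cascade} now gives a singular solution $u^\infty$, starting at a time $t_0\in J_0$. Its vorticity blows up within distance $o(1)$ of our stream torus, and hence inside $\supp(\curl\ub)$.

\emph{Step 4: back to the initial time.} Continue $u^\infty$ backward from $t_0$, and put $w=u^\infty-u^{(4)}$. As long as $\|w\|_{H^k}\le1$, the energy estimate gives, for $0\le j\le k$,
\[
\Big|\frac d{dt}\|w\|_{H^j}\Big|\lesssim_k\big(1+\|\nabla u^{(4)}\|_{L^\infty}\big)\|w\|_{H^j}+\lambda_4^{k+2}\|w\|_{H^{j-1}}+\|\cR[u^{(4)}]\|_{H^k},
\]
where the middle term is absent for $j=0$. For $t\le t_0$ the gradient of the fourth wave is less than $1$, by Proposition \ref{four}. So $\int_{-T}^{t_0}\|\nabla u^{(4)}\|_{L^\infty}\le C(\ub)T$. Induction on $j$ gives
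\begin{equation}\label{stab}
\sup_{[-T,t_0]}\|w\|_{H^k}\le e^{NT}\Big(\|w(t_0)\|_{H^k}+\sup_I\|\cR[u^{(4)}]\|_{H^k}\Big),\qquad N=N(\ub,k).
\end{equation}
The bracket is $O(\lambda_4^{-k_1})$, by Proposition \ref{cascade}, \eqref{u4} and interpolation. Thus the right side is at most $e^{-\sigma_-T}$. So $u^\infty$ exists and is smooth back to time $-T$, and
\[
\|u^\infty(-T)-\ub\|_{H^k}\le e^{-(\sigma_--2\varepsilon)T}.
\]
Given a small $\delta$, choose $K$ so that the right side equals $\delta$, and shift time by $T$. The lifespan is at most $T+1\le\frac1{\sigma'}\log\frac1\delta$. This proves (i)--(iii) and the upper bound in \eqref{life}.

Finally, every smooth solution satisfies
\[
\frac d{dt}\|u-\ub\|_{H^k}\le C(\ub,k)\big(\|u-\ub\|_{H^k}+\|u-\ub\|_{H^k}^2\big).
\]
This gives the lower bound in \eqref{life}.
\end{proof}

\section{Thin Vortex Rings}

We construct the rings of Theorem \ref{thm2} by perturbation of a vortex column, in the manner of Fraenkel \cite{Fr}. Put $F=hh'\ge0$. Let $\phi_0(\rho)$, with $\rho=|x|$, be the radial solution of $-\Delta\phi_0=F(\phi_0)$ in $\R^2$ with $\phi_0(0)=1$. Then $\phi_0'<0$ for $\rho>0$. As $\varepsilon_0\to0$, we have $F(t)\to t_+$ uniformly. So $\phi_0$ converges in $C^2_{\rm loc}$ to the Bessel function $J_0$, continued by a logarithm beyond its first zero $2.40\ldots$. In particular we may assume that $\phi_0<0$ for $\rho\ge5/2$.

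\begin{lemma}\label{thin}
For small $\beta$ there is a regular ring satisfying Theorem \ref{thm2}\textup{(i)}, such that $\phi_\beta(x)=\psi(1+\beta x_1,\beta x_2)$ converges to $\phi_0$ in $C^\infty_{\rm loc}(\R^2)$.
\end{lemma}

\begin{proof}
The Green function of the operator in \eqref{BH}, with respect to $r'dr'dz'$, is
\[
\mathcal G=\frac{rr'}{4\pi}\int_{-\pi}^\pi\frac{\cos\theta\,d\theta}{\big[(z-z')^2+r^2+r'^2-2rr'\cos\theta\big]^{1/2}} .
\]
In the variables $x,x'$, the expansion of the complete elliptic integrals gives
\[
\frac{\mathcal G}{r'}=\Big(\frac1{2\pi}+A_\beta\Big)\log\frac1{|x-x'|}+\tilde A_\beta+c(\beta),
\]
where $c(\beta)$ is a constant and $A_\beta,\tilde A_\beta\to0$ in $C^\infty_{\rm loc}$. On the disc $B_3$ we solve
\begin{equation}\label{int}
\phi=\int_{B_3}\Big(\frac{\mathcal G}{r'}-c(\beta)\Big)F(\phi)\,dx'-c_0-c_1\Big(x_1+\frac\beta2x_1^2\Big).
\end{equation}
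The unknowns are $c_0,c_1\in\R$ and a function $\phi\in C^1(\overline{B_3})$ which is even in $x_2$, with $\phi(0)=1$ and $\partial_1\phi(0)=0$. The last term in \eqref{int} is a uniform stream of speed $W=c_1/\beta$.

For $\beta=0$ there is the solution $\phi_0$, with $c_1=0$. The linearization there is Fredholm of index zero. An element $\phi$ of its kernel extends to a solution of $-\Delta\phi=F'(\phi_0)\phi$ in $\R^2$. Its angular modes $0$ and $1$ vanish, by the conditions at the origin. For a mode $j\ge2$, the quotient of the radial part by $\phi_0'$ tends to zero at $0$ and at $\infty$. So it vanishes by the maximum principle. Hence $\phi=0$, and then $c_0=c_1=0$.

The implicit function theorem gives $\phi_\beta$, and elliptic regularity gives the convergence. Extend $\psi$ to $\Pi$ by \eqref{int}, and let the swirl be zero outside $B_3$. This is a smooth steady flow with compactly supported vorticity. A level curve of $\phi_\beta$ near $\rho=11/4$ bounds the required cross-section.
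\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It remains to prove (ii). We measure length in units of $\beta$ and time in units of $\beta^2$. Near the core, $\ub_\beta$ converges smoothly to the column
\[
V(\rho)\,e_\vartheta+U(\rho)\,e_\theta,\qquad V=-\phi_0',\quad U=h(\phi_0),
\]
where $e_\vartheta$ is the direction of rotation in the cross-section. Put
\[
\Omega=V/\rho,\qquad S=\big((\rho\Omega')^2+U'^2\big)^{1/2}.
\]
The rate of strain of the column is $S/2$. At a large distance $d$ from the core, the Biot--Savart law gives $|\nabla\ub_\beta|\le Cd^{-2}$, uniformly in $\beta$. Hence $\Sigma(\ub_\beta)\to\frac12\sup S$ in these units.

On the cylinder of radius $\rho$, put $e=(\rho\Omega'e_\vartheta+U'e_\theta)/S$. In the frame rotating with the particle, the relative velocity gradient is $S\,e\otimes e_\rho$. So the covector $\zeta=e\times e_\rho$ is constant in this frame. For $v=a\,e_\rho+\tilde a\,e$, equation \eqref{wave} becomes
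\[
a'=-f\tilde a,\qquad \tilde a'=-(S-f)a,\qquad f=-\frac{2\rho\Omega\Omega'}S .
\]
Its growth rate is $\sqrt{f(S-f)}$, as in \cite{LS}. The monodromy $I+b_0\otimes n$ on the corresponding stream torus of $\ub_\beta$ converges to that of the column. Hence the line of $b_0$ converges to that of $e$, and there are periodic covectors which converge to $\zeta$. By continuity of the Floquet multipliers,
\[
\liminf_{\beta\to0}\sigma(\ub_\beta)\ge\sqrt{f(S-f)} .
\]

Now let $\varepsilon_0\to0$. In the core, $V\to J_1$ and $\rho\Omega'\to-J_2$ uniformly, where $J_1$ and $J_2$ are Bessel functions. Also $|U'|\le V$, with equality where $\phi_0\ge\varepsilon_0$. Outside the core, $S=2V/\rho$ is decreasing. Since $J_0^2+2\sum_{j\ge1}J_j^2=1$, we get
\[
\limsup_{\varepsilon_0\to0}\ \tfrac12\sup S\le\frac1{2\sqrt2}<\frac25 .
\]
At $\rho=2$ we have $J_1=0.5767\ldots$ and $J_2=0.3528\ldots$, and
\[
f(S-f)\to J_1J_2-\frac{J_1^2J_2^2}{J_1^2+J_2^2}=0.1129\ldots>\frac19 .
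\]
Fix $\varepsilon_0$ small, then take $\beta$ small, and return to the original units. This gives (ii). Since $2/3>2/5$, Theorem \ref{thm1} applies with $\sigma'=\frac13\beta^{-2}$.
\end{proof}

\end{document}
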